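# Tight Pointer Machine Bounds for Online Integer Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of online integer multiplication on pointer machines, also known as storage modification machines. The bits of two $n$-bit integers arrive least significant first, and each bit of the product is due before the next input bits are seen. We prove that $\Theta(n\log\log n)$ steps are necessary and sufficient. Offline, the same machines multiply in linear time. The lower bound holds on average, under randomisation, and when one factor is known in advance.

## 1 Introduction

Online multiplication is one of the oldest sources of superlinear time lower bounds. For Turing machines such bounds go back to Cook and Aanderaa [6] and to Paterson, Fischer and Meyer [16]. A research problem of Cook, recorded by Knuth [12, Exercise 4.3.3–15], asks for the fastest online multiplication algorithm on each kind of machine. The pointer machine is a conspicuous open case. Schönhage [18] showed that it multiplies offline in linear time, and the known online lower bounds do not apply to it. We settle this case.

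**Problem 1.1 (Online multiplication).** Let $x=\sum_{t<n}x_t2^t$ and $y=\sum_{t<n}y_t2^t$ be $n$-bit integers. In round $t=0,\dots,n-1$ we read the bits $x_t$ and $y_t$ and then output bit $t$ of $xy$.

Padding the factors with zeros gives the upper half of the product as well. Our first result is, to our knowledge, the first superlinear lower bound for this problem on pointer machines.

**Theorem 1.1.** *Every pointer machine for online multiplication takes $\Omega(n\log\log n)$ expected steps on uniformly random $x$ and $y$. This remains true if the machine is randomised, is correct only with a constant probability $\gamma>0$, and may first spend $n^{O(1)}$ uncharged steps with access to $n$ and $y$.*

The best bound previously stated for this model is $O(n\log n)$ [9, 12]. Our second result closes the gap from above.

**Theorem 1.2.** *A deterministic pointer machine solves online multiplication in $O(n\log\log n)$ steps.*

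**Corollary 1.3.** *The pointer machine complexity of online multiplication is $\Theta(n\log\log n)$.*

Online multiplication is therefore harder than offline multiplication in this model, by a factor of $\Theta(\log\log n)$. The lower bound also applies to every model that pointer machines simulate in real time, including Kolmogorov–Uspensky machines and successor RAMs [18].

### 1.1 Technical contributions

The lower bound uses the information transfer method of Pătraşcu and Demaine [17], a relative of the overlap argument of [6]. An interval of $2^j$ rounds has to pass about $2^j$ bits to the next interval. A single pointer can carry $\log n$ bits, for instance by selecting an entry of a precomputed table. The usual accounting therefore gives $n/\log n$ steps for each of $\log n$ values of $j$, which is trivial in total.

We show that a pointer passed between intervals of length $2^j$ is worth only $O(j)$ bits on average. Scale $j$ then costs $\Omega(n/j)$ steps, and these costs sum to $\Omega(n\log\log n)$. Our encoding leaves some pointers unidentified and lets the decoder work with them blindly. The new ingredient is a rule for choosing these pointers under which each step needs explaining to only a constant number of decoders among all comparable scales.

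The algorithm meets the same harmonic sum. At scale $j$ there is enough parallel work for Schönhage's batched table look-ups to process $\Theta(j)$ bits at unit cost. To use this without loss we need an online convolution circuit with $O(N\log N)$ gates on $O(\log N)$-bit words. We build one by deriving the Fourier transforms of long blocks from those of short blocks by local interpolation.

### 1.2 The pointer machine model

A pointer machine has a finite program and a constant number of registers. Its memory consists of nodes with a constant number of fields each. Registers and fields hold pointers to nodes. A step does one of the following:

- *creates* a node, whose fields point to the node itself, and places it in a register;
- *loads* a field, $r\leftarrow r'.f$, or *stores* to a field, $r.f\leftarrow r'$;
- copies a register, or branches on whether two registers are equal;
- branches on the next input bit or on a coin toss, or outputs a bit.

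The first step creates a node and places it in every register. Data from a finite set is represented by pointers to special nodes. Up to constant factors this is the model of [18]. We use the following result from that paper.

**Theorem 1.4 (Schönhage [18]).** *A pointer machine can multiply two $m$-bit integers offline in $O(m)$ steps.*

### 1.3 Limits of our bounds

Theorem 1.2 bounds the total time, and individual rounds may be slow. Its constant is large. Theorem 1.1 says nothing about RAMs with unit-cost addition, where two words can be combined in one step.

### 1.4 Previous results for online multiplication

Cook and Aanderaa [6] proved a lower bound of $\Omega(n\log n/(\log\log n)^2)$ for a class of machines with a fixed storage structure. Paterson, Fischer and Meyer [16] raised it to $\Omega(n\log n/\log\log n)$, and to $\Omega(n\log n)$ for multitape Turing machines. A recent preprint [15] beats $n\log n$ offline on multitape Turing machines, which separates the online and offline problems there. Clifford and Jalsenius [4] proved a tight cell-probe bound of $\Theta((\delta/w)\log n)$ per $\delta$-bit digit with $w$-bit cells. For bits and cells of size $\log n$, this is only a constant per round.

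Fischer and Stockmeyer [9] make any offline algorithm online at the cost of a factor $O(\log n)$. Van der Hoeven [10, 11] reduced the overhead for power series to $\exp(O(\sqrt{\log\log n}))$ by reusing the transforms of blocks. That factor still exceeds every power of $\log\log n$.

## 2 Proof overview

We write $[m]=\{0,\dots,m-1\}$ and $\mathrm e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. Logarithms are binary.

### 2.1 The lower bound

By ignoring some final rounds we may assume that $n=2^L$, with $L$ large. A round starts with its first input step and lasts until the next round starts. Steps are numbered consecutively, including the uncharged ones. Let $T\ge n$ be the number of steps in the $n$ rounds. We may assume that $\mathbb E[T]$ is finite. A coin tossed at step $s$ is the $s$th bit of a random string.

Take a complete binary tree whose leaves are the rounds. An internal vertex $v$ has *level* $j$ if its two subtrees span intervals $A$ and $B$ of $\ell=2^j$ rounds each, with $A$ first. We also write $A$ and $B$ for the steps in those rounds. Let $\mathcal C_v$ consist of $y$, the coins, and the bits of $x$ outside $A$. Let $Z_v$ be the machine's output during $B$, and put
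$$H_v=H(Z_v\mid \mathcal C_v).$$

The first lemma says that this entropy is large. Statements of this kind appear in [4, 16]. Our proof is the collision bound for multiplicative hashing [7].

**Lemma 2.1.** $H_v\ge\gamma\ell-4$.

*Proof.* Let $A$ start at round $t$, and write $x=x'+2^ta$, where $a\in[2^\ell]$ consists of the bits read in $A$. The correct output in $B$ is the upper half of the $2\ell$-bit number
$$\big(\lfloor x'y/2^t\rfloor+ay\big)\bmod 2^{2\ell}.$$
Call an integer $\delta$ with $0<|\delta|<2^\ell$ *bad* if $\delta y$ is congruent modulo $2^{2\ell}$ to an integer of absolute value below $2^\ell$. Two values of $a$ with the same correct output have a bad difference.

If $2^e$ is the largest power of two dividing $\delta$, then $e<\ell$ and $\delta y \bmod 2^{2\ell}$ is uniform on the multiples of $2^e$. So $\delta$ is bad with probability below $2^{1-\ell}$, and the number $\Delta(y)$ of bad integers has mean below $4$.

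One bit tells us whether $Z_v$ is correct. If it is, at most $1+\Delta(y)$ values of $a$ remain. By Jensen's inequality,
$$H(a\mid Z_v,\mathcal C_v)\le 1+\log 5+(1-\gamma)\ell .$$
Since $H(a\mid\mathcal C_v)=\ell$, the lemma follows. ∎

The *source* of a load $s$ is the last earlier step that wrote the field being read. It is a store or a creation. The *age* of $s$ is $s$ minus its source. The *information transfer* $IT(v)$ is the set of loads in $B$ whose source is in $A$. A load belongs to at most one such set, that of the lowest common ancestor of the two rounds involved.

As in [5], we only use sufficiently long intervals. For each power of two $J$ with $\sqrt L\le J\le L$, the *band* $\mathcal B_J$ consists of the vertices with levels $J/2\le j<J$. The next lemma is the heart of the lower bound and is proved in Section 3.

**Lemma 2.2.** *For every band,*
$$\sum_{v\in\mathcal B_J}H_v=O\Bigg(\mathbb E\Bigg[J\sum_{v\in\mathcal B_J}|IT(v)|+\sum_{s:\ \mathrm{age}(s)\le 4^J}\log\big(2\,\mathrm{age}(s)\big)+T\log J+\frac{TL}{J}\Bigg]\Bigg),$$
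*where $s$ ranges over the loads in the $n$ rounds.*

*Proof of Theorem 1.1.* The lengths $\ell$ of the vertices in $\mathcal B_J$ sum to $Jn/4$. By Lemma 2.1, the left side in Lemma 2.2 is at least $\gamma Jn/8$. Divide by $J$ and sum over the $\Omega(\log L)$ bands. The left side becomes $\Omega(n\log L)$.

On the right, the first terms contribute $O(T)$, because the sets $IT(v)$ are disjoint. A load of age $g$ contributes at most
$$\sum_{J\ge(\log g)/2}\frac{\log 2g}{J}=O(1)$$
to the second terms, since $J$ runs over powers of two. The sums of $(\log J)/J$ and of $L/J^2$ are also $O(1)$, the latter because $J\ge\sqrt L$. Hence $\mathbb E[T]=\Omega(n\log L)$. ∎

### 2.2 The upper bound

An *online convolution of length $N$* reads a pair $x_t,y_t$ and then outputs $c_t=\sum_{u\le t}x_uy_{t-u}$, for each $t\in[N]$ in turn. We use one tiling of this sum three times. It follows [9, 10].

Let $m_0<\dots<m_d$ be powers of two, and put $F_i=m_{i+1}/m_i$. Cut $x(\zeta)=\sum x_t\zeta^t$ into the *level-$i$ blocks*
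$$X^i_r=\sum_{t\in[m_i]}x_{rm_i+t}\,\zeta^t,$$
and cut $y(\zeta)$ into blocks $Y^i_r$ likewise. Define
$$S^i_r=\sum_{\substack{r'+r''=r\\ 1\le\min(r',r'')<F_i}}X^i_{r'}\,Y^i_{r''}.\tag{1}$$
Level $i$ accounts for exactly those products $x_uy_{u'}$ with $m_i\le\min(u,u')<m_{i+1}$. So, modulo $\zeta^{m_d}$,
$$x(\zeta)y(\zeta)=\sum_{\min(u,u')<m_0}x_uy_{u'}\zeta^{u+u'}+\sum_{i<d}\sum_r\zeta^{rm_i}S^i_r .\tag{2}$$

**Lemma 2.3.** *The sums $S^i_r$ for $r<m_d/m_i$ can be computed with $2m_d/m_{i+1}$ online convolutions of length $2F_i$ on the blocks and $O(1)$ additions per sum. The computation of $S^i_r$ uses only blocks of index less than $r$.*

*Proof.* Drop the index $i$. For each $g<m_d/m_{i+1}$, convolve $(X_{gF+1},\dots,X_{gF+F})$ with $(Y_1,\dots,Y_{F-1})$, padding with zeros. Do the same with $X$ and $Y$ exchanged, this time replacing $Y_1,\dots,Y_{F-1}$ by zero. Term $e$ of either convolution belongs to $S_{gF+e+2}$ and uses blocks of index at most $gF+e+1$. Every product in (1) occurs once, and each $S_r$ receives at most four terms. ∎

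The remaining work is in the following lemma, proved in Section 4.

**Lemma 2.4.** *There is a constant $D\geq 2$ such that the following holds for all large $w$. If $N=2^w$ and $2^{(D-1)w}\le\beta\le2^{2Dw}$, then a pointer machine can perform an online convolution of length $N$ on non-negative $\beta$-bit integers in $O(N\beta)$ steps.*

*Proof of Theorem 1.2.* We may assume that $n$ is a power of two known in advance. Otherwise we double a guess for $n$ whenever the input outgrows it, and replay the stored input silently. This costs a constant factor.

Choose the block lengths downwards from $m_d=n$. Given $m_{i+1}=2^\lambda$, put $w=\lfloor\lambda/D\rfloor$ and $m_i=2^{\lambda-w+1}$. Stop once $w$ is below a suitable constant. For $w\ge 3$ the exponent shrinks by a factor of at most $1-1/(2D)$. So $d=O(\log\log n)$ and $m_0=O(1)$.

Apply (2) with $\zeta=2$. At level $i$ we have $2F_i=2^w$, and $\beta=m_i$ meets the hypothesis of Lemma 2.4. Each convolution in Lemma 2.3 costs $O(m_{i+1})$, so the level costs $O(n)$.

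The integer $S^i_r$ has $O(m_i)$ bits and is available before round $rm_i$. We add it to a running carry and release the lowest $m_i$ bits of the result over the next $m_i$ rounds. This produces the contribution of level $i$ to (2) online. A finite automaton produces the first sum in (2). We add these $d+1$ bit streams with $d$ serial adders, at a cost of $O(d)$ per round. ∎

## 3 Encoding the information transfer – the proof of Lemma 2.2

Fix a band $\mathcal B_J$ and put $M=4^J$. For each vertex $v$ of the band we describe a prefix-free message from which a decoder who knows $\mathcal C_v$ recovers $Z_v$. Its expected length is at least $H_v$. It therefore suffices to bound the total length of the messages for each run of the machine.

### 3.1 Tokens and anchors

The *name* of a node is the number of the step that created it. Each creation or load produces a *token*, which we identify with that step and which points to a node. We regard registers and fields as holding tokens. Copies and stores pass tokens on unchanged.

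The *address* of a load or store is the token that specifies the node accessed. The *value* of a store is the token written. A creation is its own address and its own value.

Call a load *young* if its age is at most $M$, and *old* otherwise. We arrange the tokens in a forest:

- a creation is a root;
- the parent of a young load is the value of its source;
- the parent of an old load is its address.

The *depth* of a token is the number of old loads among the token and its ancestors. Choose a residue modulo $J$ that is taken by the depths of at most $T/J$ of the old loads in the $n$ rounds. All old loads whose depth has this residue are *checkpoints*.

The *anchor* of a token $q$ is its nearest ancestor, possibly $q$ itself, that is a checkpoint or a creation. Let $o(q)$ count the old loads on the path from $q$ up to but excluding its anchor. Then $o(q)<J$. A young load has the same node, anchor and count as its parent. An old load that is not a checkpoint has the same anchor as its address, and its count is larger by one.

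For a vertex $v$, a token is *hidden* if its anchor lies in $A$, and *visible* otherwise. Its *view* is $\bot$ if it is hidden, and the name of its node if it is visible. The point of this definition is the following property:

> $(*)$ For a given step $s$ and token $q$, there is at most one vertex for which $s\in B$ and $q$ is hidden.

Indeed, such a vertex is the lowest common ancestor of the rounds containing $s$ and the anchor of $q$.

Call $v$ *regular* if $A\cup B$ contains at most $M$ steps and $T\le n^2$. In that case names have $O(L)$ bits, and every old load in $A\cup B$ has its source before $A$. Let $\Gamma$ be the memory at the start of $A$. The decoder knows $\Gamma$ and all steps before $A$.

**Lemma 3.1.** *For a regular vertex $v$ there is a set of $2^{O(J)}$ nodes, determined by $\mathcal C_v$, that contains the node of every visible token held in a register during $A$.*

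*Proof.* Let $\mathcal S$ consist of the nodes in the registers at the start of $A$ and the nodes of the values written in the preceding $M$ steps. Take all nodes reachable from $\mathcal S$ in $\Gamma$ along fewer than $J$ fields. There are $2^{O(J)}$ of them.

We show by induction over time that the node of a visible token $q$ held during $A$ is within distance $o(q)$ of $\mathcal S$. This is clear at the start of $A$. A visible token $q$ produced in $A$ has its anchor before $A$, so it is a load and not a checkpoint. There are three cases.

- If $q$ is old, its address is visible and it reads a field unchanged since the start of $A$. The distance grows by at most one, and the count grows by one.
- If $q$ is young with source before $A$, its node is in $\mathcal S$.
- If $q$ is young with source in $A$, that source is a store, since otherwise $q$ would be hidden. The stored token was in a register earlier in $A$, and the induction hypothesis applies to it. ∎

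### 3.2 The message

The first bit says whether $v$ is regular. If it is not, $Z_v$ follows verbatim. Otherwise there is a header of $O(L)$ bits. It gives the number of steps in $A$, the program position and the views of the registers at the start of $B$, and the number of *hints* that follow. A step $s\in B$ receives a hint in four cases.

1. It is a comparison with a hidden operand. The hint is the outcome.
2. It belongs to $IT(v)$. The hint is the view of the value of its source. This value is a creation in $A$, and so hidden, or it was held in a register during $A$. By Lemma 3.1, $O(J)$ bits suffice.
3. It is a young load outside $IT(v)$, and either its address is hidden or its source is in $B$ and has a hidden address. The hint is its age, in a prefix-free code of $O(\log(2\,\mathrm{age}(s)))$ bits.
4. It is a checkpoint with a hidden address. The hint is the name of its node, in $O(L)$ bits.

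Each hint is preceded by its type and by the distance $g$ from the previous hinted step, or from the start of $B$. We write $\lfloor g/J\rfloor$ in unary and $g\bmod J$ in binary.

The decoder simulates $B$, maintaining the view of every register. It records the views of the address and value of every store and creation in $B$. The token of a creation is visible, and its name is the current step number. Comparisons are decided by names or by a hint of type 1. Only loads need further discussion.

With a hint of type 2 the load is young, so it has the view given in the hint. With a hint of type 3 the decoder can locate the source. The source is before $A$ or earlier in $B$, so the view of its value is known, and this is the view of the load. With a hint of type 4 the load is its own anchor, so the name in the hint is its view.

Suppose that a load $s$ has no hint. If its address is hidden, then $s$ is old and not a checkpoint, so its view is $\bot$. Otherwise the decoder knows the node $u$ and the field $f$ being read. The source is before $A$, or it is in $B$ and has a visible address. The decoder looks for the latest recorded write to $u.f$ with a visible address.

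- If there is one, it is the source. Then $s$ is young and takes the view of the recorded value.
- If there is none, the source is before $A$, and $s$ points to the node $u.f$ of $\Gamma$. Its anchor is that of a token produced before $A$, or that of its visible address, or $s$ itself. In each case $s$ is visible, so its view is the name of that node.

The decoder thus follows the program correctly through $B$ and obtains $Z_v$.

### 3.3 The total length

Hints of type 2 take $O(J\sum_v|IT(v)|)$ bits over the band. By $(*)$, a step receives hints of type 1 from at most two vertices, and the same holds for type 3. A checkpoint receives a hint of type 4 from at most one vertex. Types 1, 3 and 4 therefore take
$$O\Big(T+\sum_{s:\ \mathrm{age}(s)\le M}\log\big(2\,\mathrm{age}(s)\big)+\frac{TL}{J}\Big)$$
bits in total.

There are $O(T)$ hints in the band. The distances between hints sum to at most $T$ on each of its $J/2$ levels. So the distances and types take $O(T\log J)$ bits. The first bits and headers take $O(Ln/2^{J/2})=O(T)$ bits, since $J\ge\sqrt L$.

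It remains to count the irregular vertices. If $T>n^2$, their messages take at most $Jn\le T$ further bits. Otherwise each level has at most $T/M$ of them, and they take at most $\sum_{j<J}2^jT/M\le T$ further bits. Adding these bounds and taking expectations proves Lemma 2.2. ∎

## 4 Convolving long integers – the proof of Lemma 2.4

A *word circuit* of word length $W$ has wires that carry $W$ bits. Each gate applies an arbitrary function, given by a table, to two wires. A circuit for convolution is *causal* if no path leads from an input of index greater than $t$ to the output $c_t$. We prove the next lemma in Section 5.

**Lemma 4.1.** *There is a constant $K$ such that, for all large $w$ and $N=2^w$, convolution of length $N$ on integers in $[2^w]$ has a causal word circuit with $O(Nw)$ gates and word length $W\le Kw$. The circuit and its tables can be built in $2^{Kw}$ steps.*

A pointer machine cannot look up one table entry in constant time, but it can do so in bulk. The method is Schönhage's [18].

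**Lemma 4.2.** *Once built, a word circuit can be evaluated on $b\ge4^W$ independent inputs in $O(b)$ steps per gate, plus $O(W)$ steps per input or output word. For a causal circuit the evaluation is online.*

*Proof.* Represent a word by a pointer to a leaf of a complete binary tree of depth $W$ with parent pointers. Conversion to or from bits takes $O(W)$ steps. A wire is a list of $b$ such pointers, and a table is a list of rows of such pointers.

To evaluate a gate $g$, create its output list. Put each of the $b$ requests into a bucket attached to the leaf of its first operand. Then, for each leaf $u$ in turn, scan row $u$ of the table and write $g(u,u')$ into a spare field of every leaf $u'$. Each request in the bucket of $u$ can now be answered in constant time. The cost is $O(b+4^W)$.

For a causal circuit, after reading the inputs of index $t$ we evaluate the remaining gates on which $c_t$ depends. This schedule is built together with the circuit. ∎

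We now prove Lemma 2.4 with $D=2K+2$. Let $b$ be the least power of two that is at least $2\lceil\beta/w\rceil$. Then $b\ge4^W$, $\log b=O(w)$ and $bw=O(\beta)$. Building the circuit takes at most $\beta$ steps.

We first note that a discrete Fourier transform of length $b$, on $O(w)$-bit numbers and to $O(w)$ bits of accuracy, takes $O(bw)$ steps. This is a standard reduction [2, 19]. The identity
$$\mathrm e\Big(\frac{\nu t}{b}\Big)=\mathrm e\Big(\frac{\nu^2}{2b}\Big)\,\mathrm e\Big(\frac{t^2}{2b}\Big)\,\mathrm e\Big(-\frac{(\nu-t)^2}{2b}\Big)$$
turns the transform into one polynomial product and $O(b)$ products of $O(w)$-bit numbers. This count includes generating the constants by a recurrence. Packing coefficients turns the polynomial product into $O(1)$ products of $O(bw)$-bit integers. Errors grow by a factor $b^{O(1)}$, so $O(w)$ guard bits suffice. Theorem 1.4 gives the claimed time.

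Write each arriving integer in base $2^w$, and view its digits as the coefficients of a polynomial of degree less than $b/2$. Compute the transform of this polynomial to within $\epsilon=1/(24b4^w)$. For each of the $b$ frequencies we now have an online convolution of length $N$ on complex fixed-point numbers of $O(w)$ bits.

Separate real and imaginary parts, separate positive and negative parts, and cut into $w$-bit digits. Each such convolution becomes $O(1)$ convolutions on $[2^w]$. We perform them exactly, for all frequencies together, by Lemmas 4.1 and 4.2. This takes $O(Nwb)$ steps.

The true transform values have modulus at most $b2^w$. So each result is within $N(2b2^w\epsilon+\epsilon^2)\le1/8$ of its true value. The inverse transform does not increase the maximum error. We compute it to within $1/8$ and round, which recovers the integer coefficients of the required sum of polynomial products. Evaluating this polynomial at $2^w$ takes $O(bw)$ steps. The total is $O(Nbw)=O(N\beta)$. ∎

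## 5 A small causal circuit for convolution

We first handle convolutions of length about $\sqrt w$ by packing many terms into a word. We then reduce the general case to these short convolutions, one for each frequency, as in [10, 11]. The saving comes from never computing the transform of a long block afresh. The interpolation that makes this possible is in the spirit of the nonequispaced Fourier transform and butterfly algorithms [3, 8, 14].

### 5.1 Short convolutions

**Lemma 5.1.** *Let $R$ be a power of two with $2\le R\le2\sqrt w$. Convolution of length $R$ on signed $O(w)$-bit integers has a causal word circuit with $O(R\log R)$ gates and word length $O(w)$.*

*Proof.* Choose $R$ distinct primes between $2^h$ and $2^{h+1}$, where $h=\Theta(w/R)$ is so large that their product exceeds twice the absolute value of any output. Since $h=\Omega(\sqrt w)$, enough primes exist. A word can hold $R$ residues. One gate converts an input to its residues, and one gate converts an output back.

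Use the tiling (2) with $m_i=2^i$. At level $i$, divide the primes into $2^i$ consecutive groups of equal size. Store a block in $2^i$ words, where word $g$ holds all $2^i$ terms of the block modulo the primes of group $g$.

In this layout, each of the following operations takes $O(2^i)$ gates, because each resulting word depends on only two words:

- joining two level-$i$ blocks into a level-$(i+1)$ block, or splitting such a block;
- adding two level-$i$ blocks;
- forming the lower or upper half of the product of two level-$i$ blocks.

Form the input blocks by joining. Since $F_i=2$, each $S^i_r$ is a sum of at most two products. Let $U^i_r$ be block $r$ of the total contribution of levels $i$ and above to (2). It is the sum of the appropriate half of $U^{i+1}_{\lfloor r/2\rfloor}$, the lower half of $S^i_r$ and the upper half of $S^i_{r-1}$. By downward induction it uses only inputs of index less than $r2^i$.

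Finally, $c_t$ is $U^0_t$ plus the at most two products involving $x_0$ or $y_0$. Each level uses $O(R)$ gates. ∎

### 5.2 Merging spectra

Let $F$ be the power of two with $\sqrt w/2<F\le\sqrt w$, and put $d=\lceil w/\log F\rceil$. We use the tiling with $m_i=F^i$ for $i<d$ and $m_d=N$. Thus $F_i\le F$ for all $i$, and $d=O(w/\log w)$.

For $i<d$, define functions on the frequencies $\nu\in\mathbb Z/16m_i\mathbb Z$ by
$$\chi^i_t(\nu)=\mathrm e\Big(\frac{\nu t}{16m_i}\Big).$$
The *spectrum* of $P=\sum_tP_t\zeta^t$ at level $i$ is $\widehat P=\sum_tP_t\chi^i_t$. Spectra multiply pointwise. With $\langle f,g\rangle=\sum_\nu f(\nu)\overline{g(\nu)}$, we have
$$P_t=\frac{\langle\widehat P,\chi^i_t\rangle}{16m_i}\qquad\text{if }\deg P<2m_i\text{ and }t\in[2m_i].\tag{3}$$

Let $p$ be a power of two with $w\le p\le w^2$, to be fixed later as $\Theta(w)$. Let $\Lambda_u$, for $-p<u\le p$, be the Lagrange basis polynomials on these $2p$ integer points.

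For $0\le\phi<1$, the product of the numbers $|\phi-u|$ is at most $(p!)^2$, even if one factor is omitted. The denominator of $\Lambda_u$ has absolute value $(p-u)!\,(p-1+u)!\ge p!\,(p-1)!$. Hence $|\Lambda_u(\phi)|\le p$. For $|\theta|\le1/16$, the $2p$th derivative of $\phi\mapsto\mathrm e(\theta\phi)$ has modulus at most $4^{-p}$. The Lagrange remainder formula, applied to the real and imaginary parts, gives
$$\Big|\mathrm e(\theta\phi)-\sum_u\Lambda_u(\phi)\,\mathrm e(\theta u)\Big|\le\eta:=2\cdot4^{-p}.\tag{4}$$

Fix $i<d-1$ and write $m=m_i$. The *merge* $\mathcal M$ maps $F$ functions $f_0,\dots,f_{F-1}$ at level $i$ to one function at level $i+1$. For $\nu\in[16m]$ and $h\in[F]$, define
$$(\mathcal Mf)(F\nu+h)=\sum_{k\in[F]}\mathrm e\Big(\frac{k(F\nu+h)}{16F}\Big)\sum_u\Lambda_u(h/F)\,f_k(\nu+u).$$
Let $\mathcal M^*$ be its adjoint, and put $\kappa=2p^2F$.

**Lemma 5.2.**

(a) *If $f_k=\chi^i_t$ with $t\in[m]$, and the other $F-1$ functions are zero, then $\|\mathcal Mf-\chi^{i+1}_{km+t}\|_\infty\le\eta$.*

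(b) *The $\ell_\infty$ operator norm of $\mathcal M$ and the $\ell_1$ operator norm of $\mathcal M^*$ are at most $\kappa$.*

(c) *Both maps have linear circuits of size $O(Fm\log w)$ and depth $O(\log w)$. Each operation has the form $\alpha a+\alpha'a'$ with constants $\alpha,\alpha'$. These have modulus at most $1$, except in one layer, where the bound is $2p^2$.*

*Proof.* For (a), apply (4) with $\theta=t/(16m)$ and $\phi=h/F$. The inner sum is within $\eta$ of $\chi^{i+1}_t(F\nu+h)$, and the outer factor equals $\chi^{i+1}_{km}(F\nu+h)$. Part (b) follows from $|\Lambda_u|\le p$ and duality.

For (c) we exchange the two sums. For $\xi\in[16F]$, compute
$$Q(\nu,\xi)=\sum_k\mathrm e\Big(\frac{k\xi}{16F}\Big)f_k(\nu),\qquad Q'(\nu,\xi)=\sum_u\Lambda_u\Big(\frac{\xi\bmod F}{F}\Big)Q(\nu+u,\xi).$$
Then $(\mathcal Mf)(F\nu+h)=Q'(\nu,(F\nu+h)\bmod16F)$.

The array $Q$ takes $16m$ fast Fourier transforms of length $16F$. For each $\xi$, the passage to $Q'$ is a cyclic filter of length $16m$ with $2p$ fixed coefficients. Cut its output into pieces of length $\min(p,16m)$. Each piece is obtained with transforms of length $O(p)$, or of length $16m$ if $16m<p$. The filter therefore takes $O(m\log p)$ operations. The only large constants are the transforms of the filter coefficients.

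For the adjoint we perform the stages in reverse order. The selection from $Q'$ becomes filling with zeros, the filters are reversed, and the transforms are conjugated. ∎

### 5.3 The circuit – the proof of Lemma 4.1

We first describe the computation in exact complex arithmetic. A tilde marks a computed approximation to a spectrum.

1. The spectra of the level-0 blocks are the constant functions $x_r$ and $y_r$. Obtain $\widetilde X^{i+1}_r$ and $\widetilde Y^{i+1}_r$ by merging the computed spectra of their $F$ sub-blocks.
2. For each level and frequency, evaluate (1) on the computed spectra by Lemma 2.3. Call the results $\widetilde S^i_r$.
3. From level $d-1$ downwards, compute
$$G^i_r=\big(\mathcal M^*G^{i+1}_{\lfloor r/F\rfloor}\big)_{r\bmod F}+\frac{\widetilde S^i_r+\overline{\chi^i_{m_i}}\,\widetilde S^i_{r-1}}{16m_i}.$$
Here $\widetilde S^i_{-1}=0$, and the first term is absent when $i=d-1$.
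4. To obtain $c_t$, round the real part of $\sum_\nu G^0_t(\nu)$ to the nearest integer and add the products involving $x_0$ or $y_0$.

*Causality.* The computed spectrum of a block uses only that block. So $\widetilde S^i_r$ uses only inputs of index less than $rm_i$. By downward induction the same holds for $G^i_r$. Hence $c_t$ uses only inputs of index at most $t$.

*Interpolation error.* We have $\kappa\le w^5$, so $\kappa^d=2^{O(w)}$. The constants in this and the following exponents do not depend on $p$.

The coefficients of an input block sum to at most $N^2$. Let $E_i$ be the largest error in a computed input spectrum at level $i$. Lemma 5.2 gives
$$E_0=0,\qquad E_{i+1}\le\kappa E_i+\eta N^2.$$
So $E_i\le\eta2^{O(w)}$. It follows that each $\widetilde S^i_r$ has modulus $2^{O(w)}$ and is within $\eta2^{O(w)}$ of $\widehat{S^i_r}$ at every frequency. Part (b) of the lemma then gives $\|G^i_r\|_1\le2^{O(w)}$.

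Let $c^i_t$ be the coefficient of $\zeta^t$ in the total contribution of levels $i$ and above to (2). We claim that $\langle G^i_r,\chi^i_t\rangle$ approximates $c^i_{rm_i+t}$ for $t\in[m_i]$.

By (3), the second term of $G^i_r$ contributes coefficient $t$ of $S^i_r$ plus coefficient $m_i+t$ of $S^i_{r-1}$, up to an error of $\eta2^{O(w)}$. These two coefficients are exactly the contribution of level $i$. For the first term, put $k=r\bmod F$ and $G=G^{i+1}_{\lfloor r/F\rfloor}$. Lemma 5.2(a) gives
$$\big|\langle(\mathcal M^*G)_k,\chi^i_t\rangle-\langle G,\chi^{i+1}_{km_i+t}\rangle\big|\le\eta\|G\|_1 .$$
By induction, $\langle G,\chi^{i+1}_{km_i+t}\rangle$ approximates $c^{i+1}_{rm_i+t}$.

Each level thus adds an error of $\eta2^{O(w)}$. Since $\chi^0_0=1$, the sum in step 4 is within $\eta2^{O(w)}$ of $c^0_t$. We fix $p=\Theta(w)$ so that this error is at most $1/8$.

*Rounding error.* Now use fixed-point numbers with $P$ bits after the point. Each linear operation is one gate, with error $O(2^{-P})$. The convolutions of step 2 are performed exactly on the scaled integers, as four real convolutions each, by Lemma 5.1. Their results are then rounded.

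Any path through the circuit passes through $O(d)$ merges and adjoints. By Lemma 5.2(c), each of them magnifies values and errors by at most $w^{O(1)}$. The path passes through step 2 once, which magnifies them by at most $2^{O(w)}$. So all values have modulus $2^{O(w)}$, and the total rounding error is $2^{O(w)-P}$. Some $P=O(w)$ makes this at most $1/8$. Step 4 is then exact, and the word length is $O(w)$.

*Size.* On each level, steps 1 and 3 take $O(N\log w)$ gates by Lemma 5.2(c). Step 2 has $16m_i$ frequencies. Each needs $O(N/m_{i+1})$ convolutions of $O(F_i\log w)$ gates, which is again $O(N\log w)$ in total. The whole circuit has $O(dN\log w)=O(Nw)$ gates.

Every table has $2^{O(w)}$ entries, each computable in $2^{O(w)}$ steps. The circuit can therefore be built in $2^{O(w)}$ steps by ordinary methods [1, 13]. This proves Lemma 4.1 and completes the proof of Theorem 1.2. ∎
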